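\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\Bbbk}
\newcommand{\reg}{^{\rm reg}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\Camb}{\operatorname{Camb}}
\newcommand{\FS}{\operatorname{FS}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\fan}{\operatorname{fan}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\win}{\mathfrak W}

\title[Noncrossing partitions and invariant singularities]
{An equivalence between Cambrian lattices and invariant singularities for all finite reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every irreducible finite Coxeter group, we prove that the derived category of the Cambrian lattice, a partial order on the noncrossing partitions, is the Fukaya--Seidel category of a generic invariant of degree $2h+2$. This confirms a prediction of Chapoton, by one argument for all types.
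\end{abstract}

\maketitle

\section{Introduction and background}

Let $W$ be an irreducible finite Coxeter group of rank $n$, with reflection representation $V$, Coxeter number $h$ and degrees $d_1,\ldots,d_n$. The number $\Cat(W)=\prod_i(h+d_i)/d_i$ arises in several ways with no evident connection, and Coxeter--Catalan combinatorics looks for the connections. It is
\begin{itemize}
\item the number of \emph{noncrossing partitions} \cite{Be,BW}, which index the elements of Reading's \emph{Cambrian lattice} \cite{Re};
\item for Weyl groups, the number of \emph{nonnesting partitions}; and
\item the \emph{Milnor number} $\prod_i(2h+2-d_i)/d_i$ of a generic invariant $f$ of degree $2h+2$, regarded as a function on $V/W\cong\C^n$.
\end{itemize}

The first two were matched by a type-preserving bijection for the classical groups by Fink and Iriarte \cite{FI}, and by a uniformly defined bijection by Armstrong, Stump and Thomas \cite{AST}. For the third, Chapoton \cite{Ch} proposed that the equality of numbers comes from an equivalence of categories: the derived category of the Cambrian lattice should be the Fukaya--Seidel category of $f$. His evidence was the computation of Coxeter polynomials. The proposal predicts that Cambrian lattices are fractionally Calabi--Yau. This was proved for Tamari lattices by Rognerud \cite{Ro} and in general by Kleinau \cite{Kl}, both by algebraic methods.

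We prove the equivalence itself, for all $W$, including $H_3$ and $H_4$. We write $f$ as the squared length of a vector field $Z$ from the theory of multiarrangements. We then show that the locus where $Z$ is real is a generalised cluster complex, and read off Floer cohomology from its cells. The argument does not separate types, although it quotes two product formulas which were first proved type by type. It does not address Chapoton's companion conjecture on the lattice of nonnesting partitions, stated in \cite{Yi}.

Three earlier ideas are close to ours. Kleinau's proof uses objects indexed by the same generalised cluster complex. In type $A$, our cells correspond to the chambers in the spaces of stability conditions described in \cite{BQS,Ik}. Fukaya categories of symmetric products were computed from products of arcs in \cite{Au,DJL}, and our Lagrangians play the part of those products.

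The rest of this section recalls the cluster complexes (\S\ref{ssec:K}), the vector field (\S\ref{ssec:Z}) and the Fukaya--Seidel category (\S\ref{ssec:FS}). Section~\ref{sec:main} states the theorem and proves it.

\subsection{Cambrian lattices and cluster complexes}\label{ssec:K}

Let $S$ be the set of simple reflections and $N=nh/2$. Put $s^*=w_0sw_0$, and split $S=S_+\sqcup S_-$ into two sets of commuting reflections. Form a cyclic word with \emph{columns} $i\in\mathbb Z/(2h+2)$, where column $i$ lists $S_+$ for $i$ even and $S_-$ for $i$ odd. Its $n+2N$ positions are written $(s,i)$. Any $h$ consecutive columns spell the lift $\Delta$ of $w_0$ to the Artin monoid.

Let $K=K(W)$ be the simplicial complex whose facets are the sets of $n$ positions whose complement spells $\Delta^2$. It does not depend on where the word is started or on the order within columns. For a reducible group we take the join over the components. By \cite[Ch.~5]{STW}, $K$ is the generalised cluster complex of Fomin and Reading \cite{FR} with parameter $2$. We use the following facts from these sources.
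\begin{enumerate}
\item[(K1)] $K$ is flag and strongly connected. It has $\prod_i(2h+d_i)/d_i$ facets, and every ridge lies in exactly three of them.
\item[(K2)] Start the word at a position $v$ with letter $s$. The link of $v$ is isomorphic to $K(W_{S\setminus s})$. The isomorphism takes the next $n-1$ positions to the first positions of the smaller word, started so that the letters agree. It preserves the order of positions up to commutations in the smaller word.
\end{enumerate}

The three vertices completing a ridge are pairwise nonadjacent, so they lie in distinct columns and are cyclically ordered. The \emph{positive flip} of a facet at a vertex replaces that vertex by the next completion. The \emph{shift} $(s,i)[1]=(s^*,i+h)$ is an automorphism of $K$ commuting with positive flips.

The relation $\sigma_t\Delta=\Delta\sigma_{t^*}$ in the Artin monoid shows that the link of column $i$ is the join of the cyclically ordered triples
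\begin{equation}\label{eq:triple}
(t,i+1),\quad (t^*,i+h+1),\quad (t,i-1),
\end{equation}
where $t$ runs over the letters of column $i+1$. Let $B_i$ be the facet formed by columns $i$ and $i+1$, and $T_i$ the facet formed by columns $i$ and $i+h+1$. The facets $T_0,\ldots,T_h$ partition the vertices. By \eqref{eq:triple}, positive flips away from the common column lead from $T_{i+1}$ to $B_i$, and from $B_i$ to $T_i$.

For $J\subseteq S_+$, \emph{cut} the word so that it begins with the letters $S_+\setminus J$ of column $0$ and ends with the letters $J$ of that column. The \emph{window} $\win$ of this cut consists of the letters $S_+\setminus J$ of column $0$, the columns $1,\ldots,h+1$, and the letters $J^*$ of column $h+2$. Order the columns so that $\win$ is the first $n+N$ positions and $\win[1]$ is the last $n+N$. Cuts and windows starting in other columns are defined in the same way. A positive flip \emph{wraps} if the new vertex precedes the old one in the cut word. By \cite{CLS,PS,Re}:
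\begin{enumerate}
\item[(K3)] The facets contained in a window form a triangulated sphere with $\Cat(W)$ facets. The positive flips between them that do not wrap are the cover relations of a Cambrian lattice. Its least element $A$ consists of the first $n$ positions.
\end{enumerate}
We write $\Camb(W)$ for the lattice of the window with $J=\emptyset$. It is the Cambrian lattice of a bipartite Coxeter element.

\subsection{The vector field}\label{ssec:Z}

Let $V=V_\R\otimes\C$, with invariant quadratic form $Q$. We take roots of length one and identify them with linear forms. Let $C$ be the open fundamental chamber, with extreme rays spanned by the $\omega_s$. A \emph{flat} $X$ is an intersection of reflecting hyperplanes, and $X\reg$ is the complement in $X$ of the smaller flats. Put $M=V/W$.

\begin{theorem}[Terao \cite{Te}, Yoshinaga \cite{Yo}]\label{th:TY}
The module of polynomial maps $\theta:V\to V$ such that $\alpha^3$ divides $\alpha\circ\theta$ for all roots $\alpha$ is free, with generators of degrees $h+d_i-1$. The generator $Z$ of least degree, $h+1$, is $W$-equivariant and can be taken real. Its Jacobian determinant is a nonzero multiple of $\prod_{\alpha>0}\alpha^2$.
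\end{theorem}

In particular $Z$ maps every flat to itself. We put
$$f=Q\circ Z,\qquad L=Z^{-1}(V_\R),\qquad \zeta=e^{i\pi/(h+1)}.$$
Multiplication by $\zeta$ preserves $L$.

In type $A_1$ we have $Z(x)=x^3$. In type $I_2(m)$, with a complex coordinate $w$ on $V_\R$, we have $Z=(m-1)w^{m+1}+(m+1)w\bar w^m$. This has winding number $1-m$, so it maps $C$ homeomorphically onto a sector of angle $(m-1)\pi/m$.

\subsection{The Fukaya--Seidel category}\label{ssec:FS}

Fix a field $\kk$. Let $f$ be an invariant of degree $2h+2$ with an isolated critical point on $M$. Choose a smooth strictly plurisubharmonic function $\phi$ on $M$ which, outside a compact set, is positive, invariant under unit scalars and homogeneous under positive scalars. This makes $M$ a Liouville manifold whose Reeb flow is rotation by unit scalars. The function $\arg f$ defines Milnor's open book on the contact boundary. Let $F$ be a large Liouville subdomain of the page $\arg f=0$.

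The \emph{Fukaya--Seidel category} $\FS(f)$ is the triangulated envelope of the graded partially wrapped Fukaya category of $M$ with stop $F$ \cite{GPS1,GPS2}. It is invariant under deformation, so it depends neither on $\phi$ nor on $f$. Below, $\Hom$ denotes the total graded space of morphisms.

We use the standard foundations of Floer theory \cite{Se}, together with the following fact \cite{GPS2}, which identifies this category with Seidel's.
\begin{enumerate}
\item[(S1)] The Lefschetz thimbles of a morsification of $f$ form a full exceptional collection in $\FS(f)$. Its length is the Milnor number. The boundaries of the thimbles can be taken close to the page $\arg f=\pi$.
\end{enumerate}
The Reeb flow identifies a region of the boundary with $F\times(0,2\pi)$, where the second coordinate is $\theta=\arg f$.
\begin{enumerate}
\item[(S2)] If $\partial\Lambda$ and $\partial\Lambda'$ lie in this region, and $\theta$ is everywhere greater on $\partial\Lambda$ than on $\partial\Lambda'$, then $\Hom(\Lambda,\Lambda')=HF(\Lambda,\Lambda')$.
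\end{enumerate}
Indeed, the contact Hamiltonian $2\pi-\theta$ increases $\theta$ towards $2\pi$ and contracts $F$. It therefore moves $\partial\Lambda$ into the stop without meeting $\partial\Lambda'$. Such a wrapping is cofinal \cite{GPS2} and does not change Floer cohomology.

\section{An equivalence for all reflection groups}\label{sec:main}

\subsection{Statement of the central theorem}

\begin{theorem}\label{th:main}
Let $W$ be an irreducible finite Coxeter group. There are invariants of degree $2h+2$ with an isolated critical point on $V/W$. For every such $f$ and every field $\kk$, there is a triangulated equivalence
$$\FS(f)\simeq D^b(\operatorname{mod}\kk\Camb(W)),$$
where $\kk\Camb(W)$ is the incidence algebra.
\end{theorem}

On Grothendieck groups, this identifies the Euler form of the Cambrian lattice with the Seifert form of $f$, up to the usual signs. So Chapoton's criterion on Coxeter polynomials holds for every $W$. For the independence of the right side from the Coxeter element, see \cite{La} in the simply laced case.

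From now on $f=Q\circ Z$. A \emph{cell} is a component of $L\cap X\reg$ for some flat $X$. It is a \emph{top cell} if $X=V$, a \emph{ridge} if $X$ is a hyperplane, and a \emph{ray} if $X$ is a line. For example, $C$ is a top cell.

We shall see that near a ridge in $\alpha^\perp$, the function $\alpha\circ Z$ is the cube of a local coordinate. So six top cells meet along the ridge, and three modulo $W$. The \emph{positive flip} passes from one to the next by a counterclockwise half-turn of $\alpha\circ Z$.

\begin{theorem}\label{th:real}
The map $Z$ sends the closure of each top cell $T$ homeomorphically onto a simplicial cone. The cells of $L/W$ form the cone over $K(W)$, with the vertex $(s,i)$ corresponding to the ray through $\zeta^{-i}\omega_s$. This identification takes $T_0$ to $C$, takes the shift to multiplication by $\zeta$, and preserves positive flips.
\end{theorem}

Both theorems are elementary in rank one, where $f=u^3$ with $u=x^2$. We assume $n\ge2$. In \S\S\ref{ssec:local}--\ref{ssec:real} we prove Theorem~\ref{th:real} by induction on the rank, taking products for reducible groups. In \S\ref{ssec:count} we count certain cones, and in \S\ref{ssec:lag} we interpret the counts as Floer cohomology. Theorem~\ref{th:main} is proved in \S\ref{ssec:proof}.

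\subsection{Local structure}\label{ssec:local}

Let $p\ne0$ lie in $X\reg$. Write its stabiliser as a product $G=\prod_jG_j$ of irreducible groups, so that $V=X\oplus\bigoplus_jU_j$. Let $Z_j$ and $h_j$ be the vector field and Coxeter number of $G_j$.

\begin{lemma}\label{lem:local}
There are $G$-equivariant holomorphic coordinates $(x,u)$ centred at $p$ in which
$$Z=Z(p)+x+\sum_jZ_j(u_j).$$
If $p$ is real, the coordinates can be taken real, after changing the signs of some $Z_j$.
\end{lemma}

\begin{proof}
Let $Z^0$ and $Z^j$ be the components of $Z$ in $X$ and $U_j$. By Theorem~\ref{th:TY} for $G_j$, the component $Z^j$ is $c_jZ_j(u_j)$ plus terms of higher degree in $u_j$, where $c_j$ depends on the other variables. The component $Z^0$ is $G$-invariant, so it has no terms linear in $u$. Hence
$$Y_\tau=\Bigl(\tau^{-1}\bigl(Z^0(p+\tau x+\tau u)-Z(p)\bigr),\ \bigl(\tau^{-h_j-1}Z^j(p+\tau x+\tau u)\bigr)_j\Bigr)$$
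extends to $\tau=0$, with $Y_0=(d_pZ(x),(c_j(p)Z_j(u_j))_j)$.

The Jacobian of $Y_\tau$ is that of $Z$ at $p+\tau x+\tau u$, divided by $\tau^{\sum h_j\dim U_j}$. The exponent is twice the number of reflections in $G$. So the Jacobian of $Y_0$ is a nonzero multiple of the product of the $\alpha^2$ over the positive roots of $G$. It follows that $d_pZ$ is invertible on $X$ and that $c_j(p)\ne0$.

By induction $Y_0$ is finite. Over a small ball, the $Y_\tau$ for small $\tau$ thus form a family of finite maps, unramified off the hyperplanes of $G$. Their covering spaces over the complement of these hyperplanes are equivariantly isomorphic. A finite map with smooth source is recovered from this covering by normalisation.

For $\tau>0$, the map $Y_\tau$ is $Z-Z(p)$ up to linear rescalings. The rescaling of the target is isotopic to the identity through maps preserving the hyperplanes. So the germs of $Z-Z(p)$ and $Y_0$ differ by a change of coordinates in the source, and a further linear change gives the stated form. If $p$ is real, every step commutes with complex conjugation.
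\end{proof}

Euler's identity gives $(h+1)Z(p)=d_pZ(p)\ne0$. Hence $Z$ is finite, and its restriction to $X$ has degree $(h+1)^{\dim X}$ and is unramified on $X\reg$.

Since $Q$ is nondegenerate on $X$, the restriction of $f$ to $X\reg$ has no critical points. So $f$ has an isolated critical point on every flat and on $M$. By the Milnor--Orlik formula \cite{MO}, its Milnor number on $M$ is $\Cat(W)$.

The rays of $L$ are the $W$-translates of the rays through the $\zeta^k\omega_s$. Since $\zeta^{h+1}\omega_s=-\omega_s$ is conjugate to $\omega_{s^*}$, the rule in Theorem~\ref{th:real} is a bijection from the vertices of $K$ to the orbits of rays. By Lemma~\ref{lem:local}, near such a ray $L$ is the product of a line with the locus $L$ for $W_{S\setminus s}$.

\subsection{The shape of the cells}\label{ssec:cells}

In this subsection $n\ge3$. Rank two is treated at the end of \S\ref{ssec:fans}.

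\begin{lemma}\label{lem:convex}
The map $Z$ sends the closure of a top cell $T$ homeomorphically onto a convex polyhedral cone containing no line.
\end{lemma}

\begin{proof}
Pull back the spherical metric by $Z$ to the set of directions in $T$, and complete it. By Lemma~\ref{lem:local} and induction, the result is a compact connected spherical manifold with corners and locally convex boundary. Its dimension is at least two. So any two of its points are joined by a shortest path of length at most $\pi$, and $Z$ maps this path isometrically to a great arc. Thus $Z$ is injective on the completion and has convex image. The open faces of the resulting cone are images of cells.

Suppose the cone contains a line. Then it has a face which is either $X_\R$ for a flat $X$ with $\dim X\ge2$, or a half-plane in a flat $X$ with $\dim X=2$.

In the first case a branch of $(Z|_X)^{-1}$ is defined near $X_\R\setminus0$. Every loop in $X\reg$ can be moved into this neighbourhood by shrinking imaginary parts. So the covering $Z|_X$ over $X\reg$ has a section. This is impossible, as the covering is connected and has degree greater than one.

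In the second case $Z$ induces a rational map of degree $h+1$ on $\mathbb P(X)$, all of whose critical values are real. It has an inverse branch along the real projective line minus one point. The branch extends over both hemispheres, hence over the complement of that point. This forces the degree to be one, a contradiction.
\end{proof}

We write $C_T=Z(T)$. The group $W$ acts freely on top cells: an element stabilising $T$ fixes a point of the convex set $C_T$, and hence a point of $T\subseteq V\reg$.

\begin{lemma}\label{lem:simplicial}
Every cone $C_T$ is simplicial.
\end{lemma}

\begin{proof}
Let $c(Y)$ be the number of cells in $Y\reg$, with $c(0)=1$. These cells are faces of top cells, so they are homeomorphic to $\R^{\dim Y}$.

Fix a flat $X$ of dimension $d$. The size of the fibres of $Z|_X$ is constant over each stratum $Y\reg\subseteq X$, because it is determined by the local monodromy. In each flat, the complex quadric $Q=1$ and the real unit sphere have the same Euler characteristic. By inclusion and exclusion, they have the same compactly supported Euler characteristic in each stratum. So their preimages in $X$ have the same Euler characteristic.

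The preimage of the quadric is the Milnor fibre of $f|_X$, with Euler characteristic $1+(-1)^{d-1}(2h+1)^d$. The preimage of the sphere is decomposed by the cells. Therefore
$$\sum_{Y\subseteq X}(-1)^{\dim Y}c(Y)=(-2h-1)^{\dim X}.$$
The characteristic polynomial of the reflection arrangement is $\prod_i(t-d_i+1)$. M\"obius inversion now gives $c(V)=\prod_i(2h+d_i)$. By (K1), the number of orbits of top cells equals the number of facets of $K$.

Now count the orbits of pairs consisting of a top cell and one of its rays. By induction and (K2), each orbit of rays contributes the number of facets of $K$ through the corresponding vertex. The total is $n$ times the number of facets. Every $C_T$ has at least $n$ extreme rays, so each has exactly $n$.
\end{proof}

\subsection{The fan of a cell}\label{ssec:fans}

Let $T$ be a top cell which $Z$ maps homeomorphically onto a convex cone $C_T$.

\begin{lemma}\label{lem:tube}
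The map $Z$ has a holomorphic section $x_T$ over the tube $\{z:\im z\in C_T\}$, with values in $V\reg$, such that
$$x_T(e^{i\psi}Z(x))=e^{i\psi/(h+1)}x\qquad(x\in T,\ 0<\psi<\pi).$$
\end{lemma}

\begin{proof}
The inverse of $Z|_T$ extends to a neighbourhood of $C_T$. Any loop in $C_T+iV_\R$ avoiding the hyperplanes can be moved into this neighbourhood, still avoiding them, by shrinking imaginary parts. So the branch continues to a single-valued section off the hyperplanes. It extends across them by Riemann's theorem.

The Jacobian of $Z$ cannot vanish along a section, so the values lie in $V\reg$. Rotating by $\zeta^{1/2}$ gives $x_T$.
\end{proof}

A \emph{chamber} of $L$ is a component of the preimage of an open Weyl chamber. A gallery of Weyl chambers has a \emph{positive lift} from any chamber of $L$ over its start: at each wall $\alpha^\perp$, continue $Z^{-1}$ by a small counterclockwise half-turn of $\alpha$. If the wall lifts to a ridge, this is a positive flip. Otherwise we stay in the same top cell.

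Choose a chamber $P\subseteq T$ and a point $a\in Z(P)$. For $y\in V_\R$ off the hyperplanes put
$$b_T(y)=\lim_{\epsilon\to0^+}x_T(y+i\epsilon a)\in L.$$
This does not depend on $a$. Along a minimal gallery starting at $Z(P)$, the section $b_T$ follows the positive lift from $P$. By Lemma~\ref{lem:tube}, it maps $C_T$ into $T$ and $-C_T$ into $\zeta T$. So the positive lift of every minimal gallery from $Z(P)$ to $-Z(P)$ ends at $\zeta P$.

If the image of $b_T$ contains one chamber of a top cell, it contains all of them. We write $\fan(T)$ for the set of such cells. Their images under $Z$ tile $V_\R$.

\begin{lemma}\label{lem:bipartite}
For each $i$ there is a top cell, consisting of a single chamber, whose rays correspond to the vertices of $B_i$. It is related to $\zeta^{-i}C$ and $\zeta^{-i-1}C$ by the same positive flips as $B_i$ is to $T_i$ and $T_{i+1}$. After a choice of sign for $Z$, the ray $(s,j)$ is mapped by $Z$ to a ray conjugate to $\R_{>0}\,\omega_s$.
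\end{lemma}

\begin{proof}
The cone $Z(C)$ has inner normals $\pm\alpha_s$. By the real form of Lemma~\ref{lem:local} and the formula for $I_2(m)$, the normals for two noncommuting reflections have positive inner product. So we may choose the sign of $Z$ so that
$$Z(C)=\{\alpha_s>0\text{ for }s\in S_+,\ \ \alpha_t<0\text{ for }t\in S_-\}.$$
The last assertion follows, since $Z(\zeta^{-j}\omega_s)=(-1)^jZ(\omega_s)$.

Consider the section $b_C$ over the Weyl chamber $C$. This chamber shares with $Z(C)$ its face where the $\alpha_t$ vanish. It shares with $-Z(C)$ its face where the $\alpha_s$ vanish. Along both faces the local model is a product of copies of $A_1$.

It follows that all walls of the lifted chamber lie in ridges, so the lifted chamber is a top cell. Its rays pass through the $\omega_s$ and the $\zeta\omega_t$. It is obtained from $C$ by flipping the rays $\omega_t$, and flipping its rays $\omega_s$ gives $\zeta C$. This is the cell for $B_{-1}$. The Weyl chamber $-C$ gives the same with $S_+$ and $S_-$ exchanged, and rotation gives the remaining cells.
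\end{proof}

If $n=2$, each ray lies on three top cells modulo $W$. These are a rotation of $C$ and two cells from Lemma~\ref{lem:bipartite}. So all top cells are simplicial in rank two as well.

\subsection{The real locus}\label{ssec:real}

\begin{proof}[Proof of Theorem~\ref{th:real}]
It remains to match facets with orbits of top cells. We regard a match as including a bijection from the vertices of the facet to the rays of the cell. Positive flips carry such bijections along.

Let $v$ be a vertex, and let $T_i$ be the facet of that family which contains $v$. By (K2) and \eqref{eq:triple}, the link of $v$ is the complex $K$ of a parabolic subgroup, and $T_i$ becomes a facet of the same family there. By Lemma~\ref{lem:local}, the germ of $L$ at the ray of $v$ comes from the same subgroup, and $\zeta^{-i}C$ becomes its fundamental chamber.

Induction therefore gives a bijection $\varphi_v$ from the facets containing $v$ to the orbits of top cells with a marked ray over $v$. It commutes with flips at the other vertices, and it matches $T_i$ with $\zeta^{-i}C$.

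Call an edge $vv'$ \emph{good} if $\varphi_v$ and $\varphi_{v'}$ give the same match on every facet containing it. The link of an edge is strongly connected, so agreement on one facet is enough. This has two consequences.
\begin{enumerate}
\item[(i)] The edges of every $T_i$ and every $B_i$ are good. For $T_i$ this is the definition, and for $B_i$ it is Lemma~\ref{lem:bipartite}.
\item[(ii)] If two edges of a triangle of $K$ are good, so is the third.
\end{enumerate}
For $n=2$, (i) covers all edges.

For $n\ge3$, give all columns of the same parity the same order. We prove that an edge $vy$ is good by induction on the forward distance from $v$ to $y$. By (i) and (ii), it suffices to treat $y$ beyond the column after that of $v$, and to find a triangle $vy'y$ with $y'$ strictly between $v$ and $y$.

If $y$ is among the $n-1$ positions after $v$, take $y'$ in the intervening column. Otherwise use (K2) to view $y$ in the word of the link of $v$, where it is not the first occurrence of its letter. If its component has rank at least two, take for $y'$ a noncommuting letter in the preceding column of that word. If its component has rank one, take the first position of another component. In each case $y'$ is as required.

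So the $\varphi_v$ glue to a map on facets which preserves vertices and positive flips. It is injective because a facet is determined by its vertices, and surjective because each $\varphi_v$ is. The assertion about the shift can be read off on the vertices.
\end{proof}

\subsection{Counting cones}\label{ssec:count}

We now identify facets with orbits of top cells. For facets $T$ and $R$, let $\nu(T,R)$ be the number of cells of $\fan(T)$ lying over $R$.

Call a ridge of a cell $R$ in $\fan(T)$ \emph{green} if $a$ is on the same side of it as $C_R$, and \emph{red} otherwise. Crossing a green ridge is a positive flip. The cell $T$ is the only one with no red ridge, and all ridges of $\zeta T$ are red.

\begin{lemma}\label{lem:overlap}
Let $T$ and $R$ be top cells and $0<\psi<\pi$. The sections $x_T(z)$ and $e^{-i\psi/(h+1)}x_R(e^{i\psi}z)$ agree everywhere on their common domain if $R\in\fan(T)$, and nowhere otherwise. Consequently $\nu(T,R)=\nu(R,T[1])$.
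\end{lemma}

\begin{proof}
The common domain is convex, and $Z$ is unramified along both sections. So they agree everywhere or nowhere. A generic $y\in C_R$ is in the closure of the domain. There the two limits are $b_T(y)$ and the point of $R$ over $y$, which proves the first assertion.

For the second, note that $\zeta$ carries the image of $x_T$ to that of $x_{\zeta T}$. Apply the first assertion with the angles $\psi$ and $\pi-\psi$.
\end{proof}

Fix a cut, with window $\win$ and least facet $A$.

\begin{lemma}\label{lem:wraps}
For a chamber $P$, the positive lifts of all minimal galleries from $Z(P)$ to $-Z(P)$ contain the same number of wrapping flips.
\end{lemma}

\begin{proof}
Any two such galleries are related by braid moves, each passing around a face of codimension two. By Lemma~\ref{lem:local}, we may work in the local model there. If its group has rank at most one, the two sides make the same flips. The same holds for $A_1\times A_1$.

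Otherwise, by (K2), the link is $K(I_2(m))$ with $m\ge3$, with its cyclic order. Its vertices are the elements of $\mathbb Z/(2m+2)$, and its edges are the $\{j,j+1\}$ and the $\{j,j+m+1\}$. The second kind are the edges on two $4$-cycles, so an automorphism preserving positive flips is a rotation. The cells of the two kinds therefore have angles $\pi/m$ and $(m-1)\pi/m$.

On each side the two vertices are flipped alternately until the opposite cone is reached. Lift the vertices to $\mathbb Z$, so that each flip moves a vertex forward by less than a period.
\begin{itemize}
\item From $\{j,j+1\}$, one side passes through $\{j+1,j+2\},\{j+2,j+3\},\ldots$, and the other through $\{j,j+m+1\}$. Both end at $\{j+m,j+m+1\}$.
\item From $\{j,j+m+1\}$, the two sides make the flips $j\to j+m$ and $j+m+1\to j+2m+1$ in the two possible orders.
\end{itemize}
The lifted endpoints agree,  so the two sides pass the cut equally often.
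\end{proof}

\begin{proposition}\label{prop:count}
Let $T$ be a facet in $\win$.
\begin{enumerate}
\item No flip across a green ridge of $\fan(T)$ wraps.
\item The cells of $\fan(A)$ correspond bijectively to the facets in $\win$.
\item For $R$ in $\win$, we have $\nu(T,R)=1$ if $T\le R$, and $\nu(T,R)=0$ otherwise.
\end{enumerate}
\end{proposition}

\begin{proof}
Start at $A$ and flip the first $N$ positions of the word in order. By \eqref{eq:triple}, each flip moves a vertex two columns forward. We reach $A[1]$ without wrapping.

By Lemma~\ref{lem:bipartite} and the local models of type $A_1\times\cdots\times A_1$, these flips are the positive lift of a gallery, from a chamber $P_0$ over $A$. The type of the gallery is the first $N$ letters of the word. That is a reduced word for $w_0$, so the gallery is minimal. By Lemma~\ref{lem:wraps}, no minimal gallery from $Z(P_0)$ to $-Z(P_0)$ wraps. Every green ridge is crossed by such a gallery, so (1) holds for $T=A$.

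Every cell of $\fan(A)$ thus leads to $A[1]$ by flips that increase positions, and so lies over a facet in $\win$. Crossing a ridge in $\fan(A)$ corresponds to crossing it in the sphere of (K3). So all facets in $\win$ are covered equally often. A cell over $A$ has no red ridge, because no increasing flip ends at $A$. Hence there is only one such cell, which proves (2).

Now realise $T$ as a cell of $\fan(A)$, and take a chamber $P\subseteq T$. Choose a minimal gallery from $Z(P_0)$ through $Z(P)$ to $-Z(P_0)$. Take its second part, followed by the negative of its first part. This is a minimal gallery from $Z(P)$ to $-Z(P)$, whose lift runs from $P$ through $\zeta P_0$ to $\zeta P$. Its flips are increasing flips in $\win$, followed by shifts of such flips, which are increasing flips in $\win[1]$. So it does not wrap, and Lemma~\ref{lem:wraps} gives (1).

By (1), a cell of $\fan(T)$ over a facet in $\win$ can be traced back across red ridges to $T$, staying in $\win$. So it is reached from $T$ by cover relations of the Cambrian lattice.

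Conversely, consider a cover relation starting at such a cell. The flipped vertex is the first of the three completions of its ridge, so by (1) this ridge cannot be red. It is therefore green, in $\fan(T)$ and equally in $\fan(A)$. It follows by induction that the cells of $\fan(T)$ over facets in $\win$ are exactly the cells of $\fan(A)$ over facets $R\ge T$. Now (3) follows from (2).
\end{proof}

\begin{lemma}\label{lem:third}
Let $T<T'$ be a cover relation in $\win$, with common ridge $\rho$, and let $T''$ be the third facet containing $\rho$. Then
$$\nu(T',T'')=\nu(T'',T)=1,\qquad \nu(T,T'')=\nu(T'',T')=0.$$
\end{lemma}

\begin{proof}
The positive flip from $T''$ to $T$ wraps. So in $\fan(T)$ or $\fan(T')$, a cell over $T''$ has $\rho$ red, and its neighbour across $\rho$ lies over $T'$ and has $\rho$ green. Each of the two fans has exactly one cell over $T'$. Its ridge $\rho$ is red in $\fan(T)$ and green in $\fan(T')$. This gives $\nu(T,T'')=0$ and $\nu(T',T'')=1$.

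The flip from $T'[1]$ to $T''[1]$ also wraps, since $\win[1]$ is the end of the cut word. So in either fan, the cells over $T''[1]$ correspond to the cells over $T[1]$ whose ridge $\rho[1]$ is red.

By Lemma~\ref{lem:overlap}, $\nu(T,T[1])=\nu(T,T)=1$ and $\nu(T',T[1])=\nu(T,T')=1$. In $\fan(T)$ the cell over $T[1]$ is $\zeta T$, so $\rho[1]$ is red. In $\fan(T')$ it is the neighbour of $\zeta T'$ across $\rho[1]$, so $\rho[1]$ is green. Hence $\nu(T,T''[1])=1$ and $\nu(T',T''[1])=0$. Lemma~\ref{lem:overlap} turns these into the remaining two values.
\end{proof}

\subsection{Lagrangian discs}\label{ssec:lag}

Fix a small $\epsilon>0$. Call a smooth function $g:V_\R\to\R$ \emph{admissible} for $T$ if it is homogeneous of degree two outside a compact set, its gradient lies in $C_T$ everywhere, and its Hessian has norm at most $\epsilon$. Admissible functions form a convex set.

For each $a\in C_T$ there is an admissible function equal to $(a,y)$ on the unit ball. To see this, let $r_j$ span the extreme rays of $C_T$, and put $t_j=(r_j,y)$ and
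$$G(y)=\sum_jt_j\sqrt{t_j^2+\delta|y|^2}.$$
Then $\nabla G$ is a combination of the $r_j$ with coefficients at least $\sqrt\delta\,|y|$, plus an error of norm at most $n\delta|y|$. So $\nabla G\in C_T$ away from $0$ when $\delta$ is small. Take a small multiple of $G$, cut off near the unit ball, and add $(a,y)$, cut off at a very large radius.

For admissible $g$, let $\Lambda_T^\psi$ be the image in $M$ of
$$\bigl\{e^{i\psi/(h+1)}x_T(y+i\nabla g(y)):y\in V_\R\bigr\}.$$
It is an embedded copy of $\R^n$. Indeed, if the images of $x_T$ and $wx_T$ meet, then these sections agree on their convex common domain, so $wT=T$ and $w=1$. It is conical at infinity, misses the discriminant, and is Lagrangian for $dd^c|Z|^2$. Up to the choice of $g$, we have $\Lambda_T^{\psi+\pi}=\Lambda_{T[1]}^\psi$.

We shall use only finitely many admissible functions, their convex combinations, and rotations. All the resulting Lagrangians avoid a neighbourhood of $0$ and a $\C^*$-invariant neighbourhood $\mathcal N$ of the discriminant in $M\setminus0$.

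We choose $\phi$ equal to $|Z|^2$ outside these neighbourhoods. The function $|Z|^2$ is continuous and plurisubharmonic on $M$, and it is smooth and strictly plurisubharmonic off the discriminant. Add to it a small multiple of a smooth homogeneous strictly plurisubharmonic function, cut off inside $\mathcal N$. The sum is strictly plurisubharmonic on $M\setminus0$. Now apply Richberg's smoothing theorem \cite{Ri} to the corresponding metric on the compact orbifold $(M\setminus0)/\C^*$, and smooth near $0$ by a regularised maximum.

On the boundary of $\Lambda^\psi_T$ we have $\arg f=2\psi+O(\epsilon)$, and $|f|$ is bounded below. So the $\Lambda_T^\psi$ with $\pi/4\le\psi\le3\pi/4$ are isotopic away from the stop. They define an object $D_T$ of $\FS(f)$, up to shift.

\begin{lemma}\label{lem:hom}
The Floer complex of $\Lambda_T^\psi$ and $\Lambda_R^{\psi'}$, for $\pi/4\le\psi'$ and $\psi'+\pi/6\le\psi\le3\pi/4$, has $\nu(T,R)$ generators. In particular, $\dim\Hom(D_T,D_R)=\nu(T,R)$ whenever $\nu(T,R)\le1$.
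\end{lemma}

\begin{proof}
For each $w\in W$, consider the images under $Z$ of the lifts to $V$ attached to $T$ and $wR$. They are graphs of small Lipschitz constant over the transverse subspaces $e^{i\psi}V_\R$ and $e^{i\psi'}V_\R$. So they meet transversally in exactly one point. By Lemma~\ref{lem:overlap}, this comes from an intersection of the lifts exactly when $wR\in\fan(T)$. The last assertion follows from (S2).
\end{proof}

By Proposition~\ref{prop:count}, the $D_T$ for $T$ in a window form an exceptional collection.

\begin{lemma}\label{lem:triangle}
In the situation of Lemma~\ref{lem:third}, the cone $E$ of the nonzero morphism $D_T\to D_{T'}$ is a direct summand of a shift of $D_{T''}$.
\end{lemma}

\begin{proof}
Let $\Lambda_0,\ldots,\Lambda_3$ be Lagrangians for $T,T',T'',T$, with angles $3\pi/4$, $7\pi/12$, $5\pi/12$, $\pi/4$. By Lemmas~\ref{lem:third} and~\ref{lem:hom}, consecutive ones meet once, in points $q_1,q_2,q_3$. The pair $\Lambda_0,\Lambda_3$ meets once, in a point $q_0$, and the other two pairs are disjoint. We claim that
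\begin{equation}\label{eq:massey}
\mu^3(q_3,q_2,q_1)=\pm q_0 .
\end{equation}

To count polygons we may rotate all four Lagrangians together, so that their angles become $\psi_j=\pi/4-j\pi/6$. Let the ridge lie in $\alpha^\perp$, and let $b$ be a short vector in its image under $Z$. Choose the admissible functions to be linear on the unit ball, with gradients $\cos(\psi_j)\,b+(-1)^j\eta\alpha$. Here $\eta>0$ is small and the sign of $\alpha$ is chosen so that $\alpha>0$ on $C_T$.

Near the point of the rotated ridge over $ib$, Lemma~\ref{lem:local} gives coordinates $(u,z')$ on $M$. Here $z'$ is the component of $Z$ in $\alpha^\perp$, and $u^3=(\alpha\circ Z)^2$. The flat metric makes the $u$-plane a cone of angle $3\pi$.

In this chart $\Lambda_j$ is a product. Its first factor is the line tangent to the circle of radius $\eta$ at the angle $\pi/2+\psi_j+j\pi$. Its second factor is a translate of $e^{i\psi_j}(\alpha^\perp\cap V_\R)$ through $ib$.

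The successive angles between the points of tangency are $5\pi/6$, $5\pi/6$, $5\pi/6$ and $\pi/2$. So the four lines bound one convex quadrilateral in the $u$-plane. With $z'$ constant, this gives a holomorphic quadrilateral with corners $q_0,\ldots,q_3$. It is regular and rigid. In the $u$-direction it is an embedded convex polygon. In each $z'$-direction the linearised problem is that of four lines with decreasing angles in a range of length less than $\pi$, which has no kernel or cokernel.

By Stokes' theorem, every holomorphic quadrilateral with these corners has the same area $O(\eta^2)$ for $dd^c|Z|^2$. On a fixed annular region of the chart around its centre, the four Lagrangians are flat and are separated uniformly in $\eta$. So for small $\eta$ the monotonicity lemma confines the quadrilateral to the chart. Its $u$-component then accounts for all of its area, and its $z'$-component is constant. This proves \eqref{eq:massey}.

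We now suppress shifts. Since $\Hom(D_T,D_{T''})=0$, the morphism $q_2$ extends to $E\to D_{T''}$. Since $\Hom(D_{T''},D_{T'})=0$, the morphism $q_3$ lifts to $D_{T''}\to E$. By \eqref{eq:massey}, the composite $E\to D_{T''}\to E\to D_T$ is, up to sign, the canonical map, which is nonzero. The object $E$ is a mutation of an exceptional pair, so its endomorphisms are scalars. Hence $E\to D_{T''}\to E$ is an isomorphism.
\end{proof}

\begin{lemma}\label{lem:serre}
For every facet $T$ and every object $E$ of $\FS(f)$, the space $\Hom(D_T,E)$ is dual to $\Hom(E,D_{T[1]})$, up to a shift of grading.
\end{lemma}

\begin{proof}
Represent $D_T$ by $\Lambda=\Lambda_T^{3\pi/4}$. Represent $D_{T[1]}$ by its positive push-off $\Lambda^+=\Lambda_T^{5\pi/4}=\Lambda_{T[1]}^{\pi/4}$. By (S2), $\Hom(D_T,D_{T[1]})=HF(\Lambda,\Lambda^+)$, which is dual to $HF(\Lambda^+,\Lambda)$. Pairing with the continuation element of the latter gives a trace, and hence a pairing
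$$\Hom(D_T,E)\otimes\Hom(E,D_{T[1]})\to\kk$$
which is natural in $E$.

Suppose $E$ is a thimble. By (S1) and (S2), the two spaces are $HF(\Lambda,E)$ and $HF(E,\Lambda^+)=HF(\Lambda^+,E)^*$. The pairing is the one given by the continuation map $HF(\Lambda,E)\to HF(\Lambda^+,E)$. During the isotopy from $\Lambda$ to $\Lambda^+$, the value of $\arg f$ on the boundary moves from about $3\pi/2$ to about $5\pi/2$. So the boundary never meets $\partial E$, and the continuation map is an isomorphism.

The pairing is thus perfect for thimbles. By (S1) and the five lemma, it is perfect for all $E$.
\end{proof}

\subsection{Proof of the central theorem}\label{ssec:proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We showed in \S\ref{ssec:local} that $Q\circ Z$ has an isolated critical point. The invariants of degree $2h+2$ with this property form a connected Zariski open set, so it suffices to treat $f=Q\circ Z$.

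For a window $\win$, let $\mathcal D_\win$ be the triangulated subcategory generated by the $D_T$ with $T$ in $\win$. We first identify this subcategory. Shift each $D_T$ so that the generator $e_T$ of $\Hom(D_A,D_T)$ has degree zero.

Let $T<T'$ be a cover relation, with third facet $T''$. By Proposition~\ref{prop:count}(2), we have $\Hom(D_A,D_{T''})=0$. By Lemma~\ref{lem:triangle}, the nonzero morphism $D_T\to D_{T'}$ therefore takes $e_T$ to a nonzero multiple of $e_{T'}$.

Composing along chains and using Proposition~\ref{prop:count}(3), we find that for $T\le R$ the space $\Hom(D_T,D_R)$ is spanned by a unique morphism taking $e_T$ to $e_R$. These morphisms have degree zero and are closed under composition. All other spaces $\Hom(D_T,D_R)$ vanish. So $\bigoplus_TD_T$ is a tilting object of $\mathcal D_\win$, and its endomorphism algebra is the incidence algebra. For $J=\emptyset$ this gives
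$$\mathcal D_\win\simeq D^b(\operatorname{mod}\kk\Camb(W)).$$

Next we show that $\mathcal D_\win$ does not depend on the window. Let $\win'$ be obtained from $\win$ by advancing the cut by one letter. A facet $T''$ in $\win'$ but not in $\win$ contains the one new position. The ridge opposite that position lies in a second facet of $\win'$, and this facet is also in $\win$. So the ridge lies in two facets $T<T'$ of $\win$.

The object $D_{T''}$ is exceptional, hence indecomposable. By Lemma~\ref{lem:triangle} it is, up to shift, the cone of $D_T\to D_{T'}$. Thus $\mathcal D_{\win'}\subseteq\mathcal D_\win$. Advancing the cut around the cyclic word returns us to $\win$, so all these subcategories are equal. Call this subcategory $\mathcal D$.

Finally we show that $\mathcal D=\FS(f)$. The subcategory $\mathcal D$ is generated by an exceptional collection, so it is admissible. It is generated by the $D_T$ with $T$ in $\win$, and also by the $D_{T[1]}$, since $\win[1]$ is a window. By Lemma~\ref{lem:serre}, its left and right orthogonals coincide. Hence $\FS(f)=\mathcal D\oplus\mathcal D^\perp$.

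By (S1), the Grothendieck group of $\FS(f)$ is free of rank $\Cat(W)$. By (K3), so is that of $\mathcal D$. Therefore $K_0(\mathcal D^\perp)=0$. Each thimble is indecomposable and has nonzero class, so it lies in $\mathcal D$. The thimbles generate, and so $\mathcal D=\FS(f)$.
\end{proof}

\end{document}
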